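\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vfi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}

\title[Generalized Lyapunov exponents]{Generalized Lyapunov exponents and
large deviations for smooth surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the thermodynamic formula for generalized Lyapunov exponents of
positive order for every $C^\infty$ diffeomorphism of a closed surface: the
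growth rate of the $q$th moment of the derivative with respect to area is the
positive part of a geometric pressure. No hyperbolicity or recurrence is
assumed. The formula holds for all $C^\infty$ diffeomorphisms in dimension $d$
exactly when $d\le2$ or $q\ge1$. There are versions for $C^r$ maps, with a
potential, and for flows in dimension three. We deduce that the set of points
whose finite-time exponent exceeds the exponents of all SRB measures by a fixed
amount has exponentially small area. In particular, every area-preserving
$C^\infty$ surface diffeomorphism has exponential upper large deviations for
its Lyapunov exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lyapunov exponents are limits, and what one observes of a diffeomorphism $f$ of
a compact manifold $M$ is the finite-time exponent $\frac1n\log\|Df^n(x)\|$ of
a point chosen at random with respect to the volume. Since the work of Fujisaka
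\cite{Fu} and of Benzi, Paladin, Parisi and Vulpiani \cite{BPPV}, its
fluctuations have been described by the \emph{generalized Lyapunov exponents},
the growth rates of the moments of the derivative. Thermodynamic formalism
predicts their values:
\begin{equation}\label{eq:formula}
 \lim_{n\to\infty}\frac1n\log\int\|{\wedge}Df^n\|^q\,d\Leb
 =\sup_\mu\big\{h_\mu(f)+(q-1)\Sigma^+(\mu)\big\}.
\end{equation}
Here $\|{\wedge}A\|=\max_{0\le k\le\dim M}\|{\wedge^k}A\|$, the supremum is
over the ergodic invariant probability measures, $h_\mu(f)$ is the entropy, and
$\Sigma^+(\mu)$ is the sum of the positive exponents, with multiplicity. For an
area-preserving surface map $\|{\wedge}Df^n\|=\|Df^n\|$.

For Anosov systems \eqref{eq:formula} follows from the volume lemma of Bowen
and Ruelle \cite{BR}, and the associated large deviation estimates go back to
Kifer \cite{Ki} and Young \cite{Yo}. In physics the formula is also used for
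maps with no uniform hyperbolicity, where the left side is sometimes taken as
the definition of pressure; see \cite{GBP,GD,GKLT}. Rigorous large deviation
bounds for the volume beyond the uniform setting have required additional
structure, such as non-uniform expansion \cite{AP} or a Young tower
\cite{MN,RY}. The recent general results on surfaces \cite{BCS3,LuY} give large
deviations with respect to measures of maximal entropy and some other
equilibrium states, rather than area.

For arbitrary smooth maps two things are known. At $q=1$, formula
\eqref{eq:formula} is Kozlovski's integral formula for the entropy of
$C^\infty$ maps \cite{Ko} (see \cite{Am} for its use with a potential), which
Zang \cite{Za} has extended to $C^r$ surface diffeomorphisms of large entropy.
At the other end, corresponding to $q\to0$, Burguet \cite{Bu2} and Buzzi,
Crovisier and Sarig \cite{BCS2} proved that a $C^\infty$ surface diffeomorphism
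with a positive exponent on a set of positive area has a Sinai--Ruelle--Bowen
(SRB) measure. To our knowledge the range $0<q<1$, which governs the deviations
just above the typical exponent, has remained open.

The difficulty in this range is one of sign. An orbit may expand a vector and
later undo the expansion, so its finite-time exponent can be much smaller than
the exponent of the invariant measure it follows. For $q\ge1$ this error is
harmless in an upper bound, while for $q<1$ it is not. We show that on surfaces
its only effect is to replace the right side of \eqref{eq:formula} by its
positive part, and that in higher dimensions even this corrected formula fails.

\subsection{Statement of the results}

Throughout, $M$ is a closed Riemannian manifold of dimension $d\ge2$ and $\Leb$
is its normalized volume. For a continuous $\vfi:M\to\RR$ we write
$S_n\vfi=\sum_{j<n}\vfi\circ f^j$ and
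\[
 P(q,\vfi)=\sup_\mu\Big\{h_\mu(f)+(q-1)\Sigma^+(\mu)+\int\vfi\,d\mu\Big\},
 \qquad
 \beta(\vfi)=\max_\mu\int\vfi\,d\mu,
\]
with $\mu$ ergodic. Recall that $\frac1n\max S_n\vfi\to\beta(\vfi)$. We also set
\[
 P^+(q)=\max\{0,P(q,0)\},\qquad
 R(f)=\lim_{n\to\infty}\frac1n\log\max_x\|Df^n(x)\|\ge0 .
\]
The dimension enters our main estimate only through the following property.
\begin{itemize}
\item[(H)] Every ergodic measure of positive entropy has exactly one positive
Lyapunov exponent, counted with multiplicity.
\end{itemize}
By Ruelle's inequality $h_\mu\le\Sigma^+(\mu)$ \cite{Ru}, applied to $f$ and
$f^{-1}$, every surface diffeomorphism satisfies (H).

\begin{maintheorem}\label{thm:A}
Let $f$ be a $C^r$ diffeomorphism satisfying {\rm(H)}, with $1<r\le\infty$. Let
$0<q\le1$, let $\vfi$ be continuous and put $b=\beta(\vfi)+qR(f)/r$. Then
\begin{equation}\label{eq:A}
 \limsup_{n\to\infty}\frac1n\log\int\|Df^n\|^q\,e^{S_n\vfi}\,d\Leb
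 \le\max\{b,P(q,\vfi)\}.
\end{equation}
If $P(q,\vfi)>b$, then the limit exists and equals $P(q,\vfi)$.
\end{maintheorem}

On a surface, the case $q=1$, $\vfi=0$ of \eqref{eq:A} is the bound of
\cite{Za}. The slope $R(f)/r$ is also the threshold in Burguet's $C^r$ theorem
on SRB measures \cite{Bu2}. For $C^\infty$ maps we can say exactly when the
corrected formula holds.

\begin{maintheorem}\label{thm:B}
Let $d\ge2$ and $q>0$. The identity
\begin{equation}\label{eq:B}
 \lim_{n\to\infty}\frac1n\log\int\|{\wedge}Df^n\|^q\,d\Leb=P^+(q)
\end{equation}
holds for all $C^\infty$ diffeomorphisms of closed $d$-dimensional manifolds
if, and only if, $d=2$ or $q\ge1$.
\end{maintheorem}

\subsection{Large deviations on surfaces}

On a surface we denote by $\lambda^+\ge\lambda^-$ the Lyapunov exponents and by
$\mathcal S$ the set of ergodic SRB measures. By \cite{LY} these are the
ergodic measures with $h_\mu(f)=\lambda^+(\mu)>0$. Put
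\[
 a(\vfi)=\max\Big\{\beta(\vfi),\
 \sup_{\mu\in\mathcal S}\Big(\lambda^+(\mu)+\int\vfi\,d\mu\Big)\Big\},
\]
with $\sup\emptyset=-\infty$. We call a sequence of sets $E_n$
\emph{exponentially small} if $\limsup\frac1n\log\Leb(E_n)<0$.

\begin{maintheorem}\label{thm:C}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface.
\begin{enumerate}
\item For continuous $\vfi$ and $a>a(\vfi)$, the sets
$\{\log\|Df^n\|+S_n\vfi\ge an\}$ are exponentially small. They are not if
$a<\lambda^+(\mu)+\int\vfi\,d\mu$ for some $\mu\in\mathcal S$.
\item Write $\chi_n=\frac1n\log\|{\wedge}Df^n\|$. For every $a$,
\[
 \limsup_{n\to\infty}\frac1n\log\Leb\{\chi_n\ge a\}
 \le\inf_{q>0}\big(P^+(q)-qa\big).
\]
If the convex function $P^+$ is differentiable at $q>0$, with derivative $a$,
then
\[
 \lim_{\eta\to0}\liminf_{n\to\infty}\frac1n\log\Leb\{|\chi_n-a|<\eta\}
 =P^+(q)-qa,
\]
and the same holds with $\limsup$ in place of $\liminf$.
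\end{enumerate}
\end{maintheorem}

Taking $\vfi=0$, we see that $f$ has an SRB measure as soon as the sets
$\{\|Df^n\|\ge e^{an}\}$ fail to be exponentially small for some $a>0$. By the
Borel--Cantelli lemma, this hypothesis is implied by that of \cite{Bu2,BCS2}.
The next consequence assumes neither ergodicity nor any kind of mixing.

\begin{maincorollary}\label{cor:D}
Let $f$ be an area-preserving $C^\infty$ diffeomorphism of a closed surface and
let $\lambda_*$ be the essential supremum of $\lambda^+$ with respect to area.
For every $a>\lambda_*$ there are $C,c>0$ such that
\[
 \Leb\big\{x:\|Df^n(x)\|\ge e^{an}\big\}\le Ce^{-cn}
 \quad\text{for all }n\ge1 .
\]
\end{maincorollary}

For time averages, the only obstruction to exponential decay is a deficit of
expansion.

\begin{maincorollary}\label{cor:E}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface with exactly one
ergodic SRB measure $\mu$. For continuous $\vfi$ and $\omega>0$ there is
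$\eta>0$ such that the following sets are exponentially small:
\[
 \Big\{\Big|\frac1nS_n\vfi-\int\vfi\,d\mu\Big|\ge\omega\Big\}\cap
 \Big\{\frac1n\log\|Df^n\|\ge\lambda^+(\mu)-\eta\Big\}.
\]
\end{maincorollary}

\subsection{Comments and organization of the paper}

We follow curves, cutting them at each step into pieces of bounded distortion.
The subdivision is a variant of Burguet's reparametrization lemma
\cite{Bu1,Bu2}, which refines Yomdin's theory \cite{Yom}. The times at which a
piece has a definite size correspond to his geometric times, and the long
stretches between them to the neutral blocks of \cite{BCS1}. We pass from
weighted pieces to an invariant measure by Misiurewicz's argument, as is done
for large deviations in \cite{Yo} and, at hyperbolic times, in \cite{AP}.

The new ingredient is a submultiplicative weight on the pieces. It dominates
the integral in \eqref{eq:A}, and it grows at rate at most $b$ along stretches
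where the pieces stay small. If the total weight grows faster than that, long
stretches of this kind carry an exponentially small fraction of it. The limit
measure then has no neutral part, and the exponent it sees is its positive one.

We do not treat $q<0$ or lower deviations of the exponent, and we identify the
exact rate only at the values of $a$ given in Theorem~\ref{thm:C}(2).

Section~\ref{sec:ex} contains examples. The subdivision is constructed in
Section~\ref{sec:sub} and used in Section~\ref{sec:up} to prove \eqref{eq:A}.
Section~\ref{sec:low} completes the proofs of Theorems~\ref{thm:A}
and~\ref{thm:B}, and Section~\ref{sec:ld} proves Theorem~\ref{thm:C} and the
corollaries.

\section{Examples of application}\label{sec:ex}

\subsection{Area-preserving maps}

If $f$ is $C^\infty$ and preserves area, Pesin's formula for the ergodic
components of $\Leb$ gives $P(q,0)\ge0$. So \eqref{eq:formula} holds as
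written for all $q>0$. This and Corollary~\ref{cor:D} apply, for instance, to
the standard map at every value of its parameter.

\subsection{Attractors}

Let $f$ be a $C^\infty$ surface diffeomorphism and $U$ a nonempty compact set
with $f(U)\subset\operatorname{int}U$, such as a trapping disc of a H\'enon map
extended to the sphere. Let $0<q\le1$, and let $P_U(q)$ be defined as $P(q,0)$
using only measures carried by $U$. If $P_U(q)>0$, then
\[
 \lim_{n\to\infty}\frac1n\log\int_U\|Df^n\|^q\,d\Leb=P_U(q).
\]
Indeed, choose a continuous $\vfi\le0$ that vanishes on $U$ and equals
$-h_{\rm top}(f)$ outside $f^{-1}(U)$. An ergodic measure not carried by $U$
gives no mass to $f^{-1}(U)$, so $P(q,\vfi)=P_U(q)$ and Theorem~\ref{thm:A}
gives the upper bound. The lower bound is Lemma~\ref{le:tube} below.

\subsection{Flows in dimension three}

Let $f$ be the time-one map of a smooth flow on a closed $3$-manifold. An
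ergodic measure of positive entropy gives no mass to the equilibria, so it has
a zero exponent along the flow. It also has a positive and a negative exponent.
Hence (H) holds. Theorem~\ref{thm:A} thus applies to Lorenz-like flows and to
the geodesic flow of any closed surface.

\subsection{Two limitations}

The positive part in \eqref{eq:B} is needed. For the figure-eight attractor on
the sphere, the ergodic measures are the Dirac masses at a saddle and at three
sources. So $P(q,0)<0$ for $q<1$, while $\|{\wedge}Df^n\|\ge1$.

The second set in Corollary~\ref{cor:E} is needed too. Katok's area-preserving
Bernoulli map \cite{Ka79} has a fixed point with zero exponents. By
Lemma~\ref{le:tube}, the sets of points whose time averages are close to the
value of $\vfi$ at this point are not exponentially small.

\section{Subdivision of curves}\label{sec:sub}

In this section and the next, $r>1$ is finite and $0<q\le1$. Write $r=m+\alpha$
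with $m\ge1$ an integer and $0<\alpha\le1$, and let $\Hol$ denote the
$\alpha$-H\"older seminorm. We embed $M$ isometrically in a Euclidean space,
where derivatives of curves and distances are computed.

Fix $\delta\in(0,1)$ and put
\[
 g=f^N,\qquad T=N(R(f)+\delta),
\]
with $N$ so large that $\|Dg\|\le e^T$ everywhere. Constants written $C$ or
$C_0$ depend on $f$ and $r$, \emph{but not on $N$}.

\subsection{Admissible curves}

Let $\sigma$ be a curve in $M$ with $m$ derivatives on a compact interval $I$,
and suppose $v=\max_I|\sigma'|>0$. The \emph{size} of $(\sigma,I)$ is
$\ell(\sigma,I)=|I|v$. We call $(\sigma,I)$ \emph{bounded} if
\[
 |I|^{s-1}\max_I|\sigma^{(s)}|\le\frac v{10}\quad(2\le s\le m)
 \qquad\text{and}\qquad
 |I|^{r-1}\Hol_I(\sigma^{(m)})\le\frac v{10}.
\]
These notions are invariant under affine changes of parameter. On a bounded
curve $\sigma'$ varies by at most $v/10$, so
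\begin{equation}\label{eq:straight}
 |\sigma'(t)|\ge0.9\,v\qquad\text{and}\qquad
 |\sigma(t)-\sigma(t')|\ge0.9\,v\,|t-t'|\qquad(t,t'\in I).
\end{equation}
Given a scale $\eps>0$, a bounded curve is \emph{admissible} if its size is at
most $\eps$. An admissible curve is \emph{large} if its size is at least
$\eps/32$.

\begin{lemma}\label{le:sub}
There is $C_0\ge1$ such that, for each $N$ as above, there are $\eps>0$ and
$K\ge1$ with the following property. For every admissible $(\sigma,I)$, the
interval $I$ is covered by at most $K$ compact subintervals $J$, called its
\emph{children}, such that:
\begin{enumerate}
\item $(g\sigma,J)$ is admissible and $|J|\le|I|/100$;
\item the children form at most $C_0N$ families, each made of intervals with
disjoint interiors;
\item summing over the children for which $(g\sigma,J)$ is not large,
\[
 \sum\Big(\frac{|J|}{|I|}\Big)^{1-q}
 \Big(\frac{\ell(g\sigma,J)}{\ell(\sigma,I)}\Big)^{q/r}\le C_0N\,e^{qT/r}.
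\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $I=[0,1]$, so that $v=\ell(\sigma,I)\le\eps$. Put $u=(g\sigma)'$.
Extend $g$ to a neighbourhood of $M$ by composing it with the nearest point
projection. At points of $M$ the derivative of the extension has norm at most
$e^T$. By the chain rule, $u^{(m-1)}$ is $Dg(\sigma)\sigma^{(m)}$ plus terms
that contain at least two derivatives of $\sigma$ as factors. Hence
\[
 \Hol(u^{(m-1)})\le\tfrac1{10}e^Tv+A_g\,v^{1+\alpha}\le e^Tv,
\]
where $A_g$ depends only on $g$ and $r$, and $\eps$ is chosen so that the last
inequality holds. Moreover $e^{-CN}v\le|u|\le e^Tv$. So $I$ is covered by the
sets
\[
 X_k=\{t:e^kv\le|u(t)|\le e^{k+1}v\},
\]
where $k$ ranges over at most $CN$ integers, all at most $T$.

Fix $k$, and cut $I$ into $\lceil(8e^{T-k})^{1/(r-1)}\rceil$ equal intervals
$H$. On each of them
\begin{equation}\label{eq:taylor}
 |H|^{r-1}\Hol(u^{(m-1)})\le e^kv/8,
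\end{equation}
so $u$ is within $e^kv/8$ of its Taylor polynomial $Q$ of degree $m-1$ at an
endpoint of $H$. The set $\{t\in H:e^kv/2\le|Q(t)|\le3e^kv\}$ contains
$X_k\cap H$ in its interior relative to $H$. It has at most $4m$ components,
because $|Q|^2$ is a polynomial of degree at most $2m-2$. Let $\mathcal J_k$
consist of the components that are not points, for all $H$. These intervals
cover $X_k$ and have disjoint interiors, and
\[
 \#\mathcal J_k\le Ce^{(T-k)/(r-1)},\qquad
 e^kv/4\le|u|\le4e^kv\ \text{ on each }J'\in\mathcal J_k .
\]
Inequality \eqref{eq:taylor} holds on $J'$ as well. Comparing $u$ with its
Taylor polynomial on $J'$ and applying Markov's inequality to that polynomial,
we get $|J'|^j\max_{J'}|u^{(j)}|\le Ce^kv$ for $1\le j\le m-1$. Since
$|u|\ge e^kv/4$ on $J'$, there is an integer $\kappa=\kappa(r)\ge100$ such that
$(g\sigma,J)$ is bounded whenever $J\subset J'$ and $|J|\le|J'|/\kappa$.

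Cut each $J'\in\mathcal J_k$ into
$\max\{\kappa,\lceil\ell(g\sigma,J')/\eps\rceil\}$ equal parts. These parts
form the $k$th family of children. Items (1) and (2) are clear. The number of
children is bounded in terms of $g$, since $\ell(g\sigma,J')\le e^T\eps$.

If $J'$ is cut into more than $\kappa$ parts, their number is at most
$2\ell(g\sigma,J')/\eps$. As $|u|$ varies on $J'$ by a factor of at most $16$,
they are all large. So the $k$th family has $n_k\le\kappa\,\#\mathcal J_k$
children that are not large. Put $\gamma=q/r$, and note that
$q-\gamma=(r-1)\gamma$. Using $\ell(g\sigma,J)\le4e^kv|J|$, H\"older's
inequality and $\sum|J|\le1$, we bound their contribution to (3) by
\[
 (4e^k)^\gamma\sum|J|^{1-q+\gamma}\le4e^{\gamma k}\,n_k^{\,q-\gamma}
 \le Ce^{\gamma k}e^{\gamma(T-k)}=Ce^{\gamma T}.
\]
Summing over $k$ proves (3).
\end{proof}

\subsection{Chains and large times}

Fix a choice of children for every admissible curve. A \emph{chain} of length
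$n$ for $(\sigma,I)$ is a sequence $\mathbf J=(J_0,\dots,J_n)$ in which $J_0=I$
and $J_{j+1}$ is a child of $(g^j\sigma,J_j)$. The last intervals $J_n$ of the
chains cover $I$. We write $\ell_j=\ell(g^j\sigma,J_j)$, and call $j$ a
\emph{large time} of the chain if $\ell_j\ge\eps/32$.

Let $\pi:\widehat M\to M$ be the projective tangent bundle and $\hat g$ the map
induced on it by $g$. Define
\[
 \rho(x,[v])=\log\frac{|Dg(x)v|}{|v|},\qquad
 \hat\sigma(t)=\big(\sigma(t),[\sigma'(t)]\big).
\]
We write $\widehat S_n$ for Birkhoff sums of $\hat g$. By \eqref{eq:straight},
for $t\in J_n$ and $0\le j<j'\le n$,
\begin{equation}\label{eq:dist}
 0.9\,\frac{\ell_{j'}}{\ell_j}\le
 \frac{|J_{j'}|}{|J_j|}\exp\widehat S_{j'-j}\rho\big(\hat g^j\hat\sigma(t)\big)
 \le\frac1{0.9}\,\frac{\ell_{j'}}{\ell_j}.
\end{equation}
We have $|J_{j'}|\le100^{-(j'-j)}|J_j|$, $\ell_j\le\eps$ and $90/32>e$. So large
times are hyperbolic times along the curve:
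\begin{equation}\label{eq:hyp}
 j'\text{ is a large time}\quad\Longrightarrow\quad
 \widehat S_{j'-j}\rho\big(\hat g^j\hat\sigma(t)\big)\ge j'-j
 \quad\text{for all }j<j'.
\end{equation}

\section{Upper bound for the moments}\label{sec:up}

Put $\Phi=S_N\vfi$, regarded also as a function on $\widehat M$. The
\emph{weight} of a chain of length $n$ is
\[
 w(\mathbf J)=\Big(\frac{|J_n|}{|J_0|}\Big)^{1-q}
 \Big(\frac{\ell_n}{\ell_0}\Big)^{q/r}
 \max_{t\in J_n}e^{\widehat S_n\Phi(\hat\sigma(t))}.
\]
Let $W_n<\infty$ be the supremum, over all admissible curves, of the total
weight of the chains of length $n$. If a chain is split into two consecutive
chains, its weight is at most the product of their weights. Hence
$W_{n+n'}\le W_nW_{n'}$, and
\[
 \Lambda=\lim_{n\to\infty}\frac1n\log W_n=\inf_n\frac1n\log W_n
\]
exists. Set
\[
 \Lambda_0=\log(4C_0N)+\frac{qT}r+\max\Phi .
\]
By Lemma~\ref{le:sub}(3), for every admissible curve the chains of length $n$
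with no large time in $\{1,\dots,n\}$ have total weight at most
$e^{n\Lambda_0}$.

\begin{proposition}\label{pr:main}
If $f$ satisfies {\rm(H)} and $\Lambda>\Lambda_0$, then
$\Lambda\le NP(q,\vfi)+\log(4C_0N)$.
\end{proposition}

The proof takes the next three subsections, in which we assume
$\Lambda>\Lambda_0$.

\subsection{Long stretches without large times are negligible}

For $i\ge1$ put $\theta_i=1/i$ and choose an integer $p_i$ with
\[
 \frac1{p_i}\log(2W_{p_i})\le\Lambda+\frac{\theta_i}2(\Lambda-\Lambda_0).
\]
Fix $i$, write $p=p_i$ and $\theta=\theta_i$, and let $n$ be a multiple of $p$.
Split $\{1,\dots,n\}$ into $n/p$ consecutive blocks of length $p$. A block is
\emph{empty} for a chain if it contains no large time, and the chain is
\emph{$i$-regular} if it has fewer than $\theta n/p$ empty blocks.

An empty block contributes at most $e^{p\Lambda_0}$ to the total weight, and
any block contributes at most $W_p$, where $W_p\ge e^{p\Lambda}$. Summing over
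the possible sets of empty blocks, the chains that are not $i$-regular have
total weight at most
\[
 2^{n/p}\,W_p^{n/p}\Big(\frac{e^{p\Lambda_0}}{W_p}\Big)^{\theta n/p}
 \le\exp\Big(n\Lambda-\frac\theta2(\Lambda-\Lambda_0)n\Big).
\]
On the other hand $W_n\ge e^{n\Lambda}$. So there are integers $n_k\to\infty$,
with $n_k$ a multiple of $p_1\cdots p_k$, and admissible curves
$(\sigma_k,I_k)$ such that
\begin{equation}\label{eq:good}
 \sum_{\mathbf J\in G_k}w(\mathbf J)\ge\tfrac14e^{n_k\Lambda},
\end{equation}
where $G_k$ is the set of chains of length $n_k$ for $(\sigma_k,I_k)$ that are
$i$-regular for all $i\le k$.

Call $j\in\{0,\dots,n_k-1\}$ an \emph{$i$-good} time of a chain if there is a
large time in $(j,j+2p_i]$. This holds whenever the first block to the right of
$j$ exists and is not empty. Thus, for $i\le k$, a chain in $G_k$ has at most
\[
 D_{i,k}=\theta_in_k+p_i
\]
times that are not $i$-good. It also has a large time not exceeding $D_{i,k}$.

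\subsection{The limit measure}

For $\mathbf J\in G_k$ choose $t\in J_{n_k}$ realizing the maximum in
$w(\mathbf J)$, and put $\hat x_{\mathbf J}=\hat\sigma_k(t)$. Let
$\psi=\Phi-(1-q)\rho$, a continuous function on $\widehat M$. Define
\[
 Z_k=\sum_{\mathbf J\in G_k}e^{\widehat S_{n_k}\psi(\hat x_{\mathbf J})},\qquad
 \tau_k=\frac1{Z_k}\sum_{\mathbf J\in G_k}
 e^{\widehat S_{n_k}\psi(\hat x_{\mathbf J})}\delta_{\hat x_{\mathbf J}},\qquad
 \hat\mu_k=\frac1{n_k}\sum_{j<n_k}\hat g^j_*\tau_k .
\]
Along a subsequence, $\hat\mu_k$ converges to a $\hat g$-invariant probability
measure $\hat\mu$. Put $\mu=\pi_*\hat\mu$.

\begin{lemma}\label{le:pos}
For $\hat\mu$-almost every $\hat x$,
$\lim_n\frac1n\widehat S_n\rho(\hat x)\ge1$.
\end{lemma}

\begin{proof}
Let $F_i$ be the closed set of points with $\widehat S_l\rho\ge l$ for some
$1\le l\le2p_i$. By \eqref{eq:hyp}, $\hat g^j\hat x_{\mathbf J}\in F_i$ whenever
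$j$ is $i$-good. Hence $\hat\mu_k(F_i)\ge1-D_{i,k}/n_k$ for $k\ge i$, and
$\hat\mu(F_i)\ge1-\theta_i$. So almost every point lies in $\bigcup_iF_i$, and
by invariance so do all its iterates. Concatenating, we get
$\widehat S_n\rho\ge n$ for infinitely many $n$. Birkhoff's theorem concludes
the proof.
\end{proof}

\begin{lemma}\label{le:ent}
We have $h_\mu(g)+\int\psi\,d\hat\mu\ge\Lambda-\log(4C_0N)$.
\end{lemma}

\begin{proof}
Fix $i$, and let $k\ge i$ and $n=n_k$. A chain in $G_k$ has a large time not
exceeding $D_{i,k}$, so $\ell_0\ge e^{-TD_{i,k}}\eps/32$. Since $\ell_n\le\eps$,
inequality \eqref{eq:dist} gives
\[
 w(\mathbf J)\le2\Big(\frac{\ell_n}{\ell_0}\Big)^{1-q+q/r}
 e^{\widehat S_n\psi(\hat x_{\mathbf J})}
 \le64\,e^{TD_{i,k}}e^{\widehat S_n\psi(\hat x_{\mathbf J})}.
\]
With \eqref{eq:good}, this yields
\begin{equation}\label{eq:Z}
 \liminf_{k\to\infty}\frac1{n_k}\log Z_k\ge\Lambda-T\theta_i .
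\end{equation}

Let $\xi$ be a finite partition of $M$ with $\mu(\partial\xi)=0$ and diameter
less than $e^{-2p_iT}\eps/100$. Put $\xi^n=\bigvee_{j<n}g^{-j}\xi$. We claim
that each atom of $\xi^n$ contains $\pi\hat x_{\mathbf J}$ for at most
\[
 B_k=(4C_0N)^nK^{D_{i,k}}
\]
chains $\mathbf J\in G_k$.

To see this, fix the atom and the set of $i$-good times, for which there are at
most $2^n$ choices. Suppose $J_0,\dots,J_j$ are known. There are always at most
$K$ choices for $J_{j+1}$. Assume that $j$ is $i$-good, and put
$v=\max_{J_j}|(g^j\sigma_k)'|$. Then $J_{j+1}$ contains an interval $J_{j'}$
with $j'$ a large time and $j'\le j+2p_i$, so
\[
 |J_{j+1}|\ge\frac{e^{-2p_iT}\eps}{32\,v}.
\]
By \eqref{eq:straight}, the parameters in $J_j$ that $g^j\sigma_k$ sends into
the prescribed atom of $\xi$ lie in an interval shorter than this. The child
$J_{j+1}$ must meet that interval. This leaves at most two choices in each of
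the families of Lemma~\ref{le:sub}(2), and the claim follows.

The probability vector
$(Z_k^{-1}e^{\widehat S_n\psi(\hat x_{\mathbf J})})_{\mathbf J\in G_k}$ has
entropy $\log Z_k-n\int\psi\,d\hat\mu_k$. By the claim,
\[
 H_{\pi_*\tau_k}(\xi^n)\ge\log Z_k-n\int\psi\,d\hat\mu_k-\log B_k .
\]
Because $\mu(\partial\xi)=0$, Misiurewicz's argument
\cite[proof of Theorem~9.10]{Wa} gives
$h_\mu(g)\ge\limsup_k\frac1{n_k}H_{\pi_*\tau_k}(\xi^{n_k})$. Using
\eqref{eq:Z}, we obtain
\[
 h_\mu(g)+\int\psi\,d\hat\mu\ge\Lambda-\log(4C_0N)-\theta_i(T+\log K).
\]
The measure $\hat\mu$ does not depend on $i$, so we may let $i\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:main}}

The entropy of $\mu$ is the average of the entropies of the projections of the
ergodic components of $\hat\mu$. So Lemmas~\ref{le:pos} and~\ref{le:ent}
provide an ergodic $\hat\nu$, with projection $\nu$, such that
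\begin{equation}\label{eq:erg}
 \int\rho\,d\hat\nu\ge1,\qquad
 h_\nu(g)-(1-q)\int\rho\,d\hat\nu+\int\Phi\,d\nu\ge\Lambda-\log(4C_0N).
\end{equation}
The right side exceeds $\max\Phi$, because $\Lambda>\Lambda_0$. Hence
$h_\nu(g)>0$.

The measure $\bar\nu=\frac1N\sum_{j<N}f^j_*\nu$ is $f$-ergodic. Its entropy and
exponents are those of $(g,\nu)$ divided by $N$, and
$\int\Phi\,d\nu=N\int\vfi\,d\bar\nu$. By the theorems of Birkhoff and
Oseledets, $\int\rho\,d\hat\nu$ is a Lyapunov exponent of $(g,\nu)$. It is
positive, so (H) gives $\int\rho\,d\hat\nu=N\Sigma^+(\bar\nu)$. Thus the left
side of the second inequality in \eqref{eq:erg} is at most $NP(q,\vfi)$.\qed

\subsection{Proof of the bound \eqref{eq:A}}

Let $(\sigma,I)$ be admissible. On the last interval $J_n$ of a chain we have
$|(g^n\sigma)'|\le\ell_n/|J_n|$. Also
$\ell_n^q\le\eps^q(\ell_n/\ell_0)^{q/r}$, since $\ell_0,\ell_n\le\eps$.
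Therefore
\[
 \int_I|(g^n\sigma)'|^q\,e^{S_{nN}\vfi\circ\sigma}\,dt
 \le\sum_{\mathbf J}|J_n|^{1-q}\ell_n^q\max_{J_n}e^{S_{nN}\vfi\circ\sigma}
 \le|I|^{1-q}\eps^q\,W_n .
\]
Cover $M$ by finitely many smoothly embedded closed cubes, so small that all
segments crossing them parallel to a coordinate axis are admissible. In such a
cube $\|Dg^n\|$ is at most a constant times the largest partial derivative of
$g^n$. By Fubini's theorem,
$\int\|Dg^n\|^qe^{S_{nN}\vfi}\,d\Leb$ is at most a constant times $W_n$.
Replacing $nN$ by $nN+j$, with $j<N$, only changes the constant. So the left
side of \eqref{eq:A} is at most $\Lambda/N$. By Proposition~\ref{pr:main},
\[
 \frac\Lambda N\le\frac{\log(4C_0N)}N+
 \max\Big\{\frac{q(R(f)+\delta)}r+\frac{\max S_N\vfi}N,\ P(q,\vfi)\Big\}.
\]
Let $N\to\infty$ and then $\delta\to0$. This proves \eqref{eq:A} for finite
$r$, and the case $r=\infty$ follows by letting $r\to\infty$.\qed

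\section{Lower bound and the role of the dimension}\label{sec:low}

\subsection{The volume of tubes}

The following estimate is a variant of those of Przytycki \cite{Pr}, Newhouse
\cite{Ne} and Young \cite{Yo}. We prove the form we need.

\begin{lemma}\label{le:tube}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism, $0<\alpha\le1$, and let $\mu$ be an
ergodic measure with $k\ge0$ positive exponents. For continuous $\vfi$ and
$\eta>0$, let $E_n$ be the set of points within distance $\eta$ of $\supp\mu$
at which
\[
 \frac1n\log\|{\wedge^k}Df^n\|\ge\Sigma^+(\mu)-\eta
 \qquad\text{and}\qquad
 \Big|\frac1nS_n\vfi-\int\vfi\,d\mu\Big|\le\eta .
\]
Then $\liminf_n\frac1n\log\Leb(E_n)\ge h_\mu(f)-\Sigma^+(\mu)$.
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma^+(\mu)$. Take $\zeta>0$ much smaller than $\eta$ and than
all positive exponents. By the Oseledets--Pesin reduction theorem
\cite[Theorem~S.2.10]{KH}, there are a set $\Gamma\subset\supp\mu$ with
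$\mu(\Gamma)>1/2$ and a constant $A$ as follows. For $x\in\Gamma$ and $j\ge0$,
the space $T_{f^jx}M$ has a Euclidean norm $|\cdot|_j$ with
$A^{-1}|\cdot|\le|\cdot|_j\le Ae^{\zeta j}|\cdot|$. In these norms the Oseledets
spaces are orthogonal, and $Df$ stretches vectors of exponent $\lambda$ by a
factor in $[e^{\lambda-\zeta},e^{\lambda+\zeta}]$. We may also assume that
$\frac1nS_n\vfi\to\int\vfi\,d\mu$ uniformly on $\Gamma$. By Katok's entropy
formula \cite[Theorem~1.1]{Ka80}, there is $\eps_0>0$ such that, for all large
$n$, $\Gamma$ contains an $(n,\eps_0)$-separated set with at least
$e^{n(h_\mu(f)-\zeta)}$ points.

Fix $x\in\Gamma$ and put $\varrho=e^{-6\zeta n/\alpha}$. For $j<n$, let $f_j$
be $f$ read in exponential coordinates at $f^jx$ and $f^{j+1}x$. In the new
norms, on the ball of radius $3e^{2\zeta n}\varrho$, the map $f_j-Df(f^jx)$ has
size $O(e^{5\zeta n}\varrho^{1+\alpha})=o(\varrho)$ and derivative
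$O(e^{3\zeta n}\varrho^\alpha)=o(1)$, uniformly in $j$ and $x$.

Let $E^u_j$ be the sum of the Oseledets spaces with positive exponent and
$E^{cs}_j$ the sum of the others. For $w\in E^{cs}_0$ with $|w|_0\le\varrho$,
start from the constant graph with value $w$ over the $\varrho$-ball of
$E^u_0$. For large $n$, the graph transform gives inductively graphs over the
$\varrho$-balls of $E^u_j$, $j\le n$, each contained in the image of the
previous one. They have slope $o(1)$ and height at most $e^{2\zeta j}\varrho$.
Read in the $E^u$ coordinates, each step is expanding, with Jacobian between
$e^{\Sigma-(d+1)\zeta}$ and $e^{\Sigma+(d+1)\zeta}$.

So the points of the first graph that follow all these graphs have
$k$-dimensional volume at least $c\varrho^ke^{-n(\Sigma+(d+1)\zeta)}$. At these
points $\|{\wedge^k}Df^n\|\ge ce^{n(\Sigma-(2d+1)\zeta)}$ in the original
metric. Here $c>0$ does not depend on $x$ or $n$. Integrating over $w$, we get
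a set of volume at least $c'\varrho^de^{-n(\Sigma+(d+1)\zeta)}$ whose orbits
stay $o(1)$-close to that of $x$ up to time $n$. For large $n$ these sets lie
in $E_n$, and they are disjoint for $(n,\eps_0)$-separated points $x$. Summing
their volumes and letting $\zeta\to0$ proves the lemma.
\end{proof}

Letting $\eta\to0$, we obtain for all $q>0$
\begin{equation}\label{eq:low}
 \liminf_{n\to\infty}\frac1n\log\int\|{\wedge^k}Df^n\|^qe^{S_n\vfi}\,d\Leb
 \ge h_\mu(f)+(q-1)\Sigma^+(\mu)+\int\vfi\,d\mu .
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
Suppose $P(q,\vfi)>b$. Since $b\ge\beta(\vfi)$ and $q\le1$, the ergodic
measures that nearly attain $P(q,\vfi)$ have positive entropy. By (H) they have
$k=1$, and \eqref{eq:low} matches the bound \eqref{eq:A}.
\end{proof}

\subsection{Theorem~\ref{thm:B} when $d=2$ or $q\ge1$}

The lower bound in \eqref{eq:B} always holds, by \eqref{eq:low} and because
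$\|{\wedge}Df^n\|\ge1$.

Let $d=2$ and $q\le1$. Then
$\|{\wedge}Df^n\|=\max\{1,\|Df^n\|,|\det Df^n|\}$, and
$\int|\det Df^n|^q\,d\Leb\le1$ by Jensen's inequality. The upper bound follows
from Theorem~\ref{thm:A}.

For $q\ge1$ we follow Kozlovski \cite{Ko}. Let $B(x,n,\eps_0)$ denote the open
dynamical ball. Yomdin's theorem \cite{Yom} says that, for $C^\infty$ $f$ and
$\delta>0$, there are $r$, $\eps_0$ and $A$ with the following property. If
$\sigma:[0,1]^k\to M$ has derivatives up to order $r$ bounded by $1$, then the
$k$-volume of $f^n\circ\sigma$ on $\sigma^{-1}B(x,n,\eps_0)$, counted with
multiplicity, is at most $Ae^{\delta n}$ for all $x$ and $n$. Applying this to
the coordinate $k$-planes of finitely many small cubes and using Fubini's
theorem, we get
\[
 \int_{B(x,n,\eps_0)}\|{\wedge}Df^n\|\,d\Leb\le A'e^{\delta n}.
\]
Put $a_n=\|{\wedge}Df^n\|^{q-1}$. Choose a point $x_1$ where $a_n$ is largest,
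remove $B(x_1,n,\eps_0)$, and repeat on what is left. The process ends with an
$(n,\eps_0/2)$-separated set $Y_n$ such that
\[
 \int\|{\wedge}Df^n\|^q\,d\Leb\le A'e^{\delta n}\sum_{x\in Y_n}a_n(x).
\]
As $q\ge1$, the sequence $\log a_n$ is subadditive. By the subadditive
variational principle \cite[Theorem~1.1]{CFH}, the last sum grows at rate at
most $\sup_\mu\{h_\mu(f)+\lim\frac1n\int\log a_n\,d\mu\}=P(q,0)$. Letting
$\delta\to0$ finishes the proof.\qed

\subsection{A counterexample when $d\ge3$ and $q<1$}

The idea is to contract a transverse direction strongly for a short time, so
that it can then be expanded for a long time with no loss of volume.

Let $g_0$ be an orientation-preserving $C^\infty$ diffeomorphism of the Riemann
sphere $S$ that equals $z\mapsto2z$ near the closure of $U=\{|z|<1\}$ and has a
non-trivial hyperbolic attractor whose basin meets $U$. A Plykin
diffeomorphism, modified near one of its sources, will do. There are a closed
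disc $V\subset\{1/2<|z|<1\}$ in that basin and $c_1,\lambda>0$ such that
$\|Dg_0^n\|\ge c_1e^{\lambda n}$ on $V$ for all $n\ge0$.

The group of diffeomorphisms of a disc that are the identity near the boundary
is connected. So there is a smooth family of diffeomorphisms $g_y$ of $S$,
indexed by $y\in\RR/\mathbb Z$, such that $g_y(z)=2z$ on $U$, $g_y=g_0$ for
$|y|\le1/4$, and $g_{1/2}(z)=2z$ on all of $S$. Note that every $g_y$ maps
$S\setminus U$ into itself.

Let $\phi^t$ be a smooth flow on $\RR/\mathbb Z$ whose only fixed points are
$0$ and $1/2$, and whose vector field is $y\,\partial_y$ for $|y|\le1/4$. Put
$c=h_{\rm top}(g_0)/(1-q)>0$ and take $A>c$. Choose a smooth $t:S\to[-A,c]$
equal to $-A$ on $\{|z|\le1/2\}$ and to $c$ outside $U$. Define a
diffeomorphism of $S\times\RR/\mathbb Z$ by
\[
 f(z,y)=\big(g_{y'}(z),y'\big),\qquad y'=\phi^{t(z)}(y).
\]

An ergodic measure $\mu$ is carried by $\{z=0\}$ or by $\{z\notin U\}$. In both
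cases $y$ evolves under a fixed map $\phi^t$ with $t\ne0$, so $\mu$ is carried
by $\{y=0\}$ or by $\{y=1/2\}$. Its entropy vanishes unless it is carried by
$\{z\notin U,\ y=0\}$. In that case $c$ is one of its exponents and
$h_\mu(f)\le h_{\rm top}(g_0)=(1-q)c$. Hence $P^+(q)=0$.

Given a large $n$, let $j=\lceil cn/A\rceil$, and take $z\in2^{-j}V$ and
$|y|<1/4$. The first $j$ iterates multiply $y$ by $e^{-Aj}\le e^{-cn}$, and each
later one multiplies it by at most $e^c$. So $|y|<1/4$ up to time $n$, and the
first coordinate follows $g_0$. On this set, whose volume is of order $4^{-j}$,
the norm $\|Df^n\|$ is at least a constant times $e^{\lambda(n-j)}$. Therefore
\[
 \liminf_{n\to\infty}\frac1n\log\int\|Df^n\|^q\,d\Leb
 \ge q\lambda\Big(1-\frac cA\Big)-\frac cA\log4,
\]
which is positive for large $A$. Thus \eqref{eq:B} fails, and (H) cannot be
dropped from Theorem~\ref{thm:A}.

For $d>3$, take the product of $f$ with a north--south diffeomorphism of the
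sphere of dimension $d-3$. This keeps $P^+(q)=0$ and does not decrease
$\|Df^n\|$. The proof of Theorem~\ref{thm:B} is complete.\qed

\section{Exponential decay on surfaces}\label{sec:ld}

To let $q$ tend to zero we use the following result of Buzzi, Crovisier and
Sarig \cite[Theorem~C and the comment after it]{BCS1}. The exponents of a
non-ergodic measure are understood as integrals.

\begin{theorem}\label{thm:bcs}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface. Let $\nu_k$ be
ergodic measures converging to $\mu$, such that $h_{\nu_k}(f)$ and
$\lambda^+(\nu_k)$ have positive limits. Then $\mu=(1-s)\mu_0+s\mu_1$ for some
$0<s\le1$ and invariant probability measures $\mu_0,\mu_1$, with
\[
 \lim_kh_{\nu_k}(f)\le s\,h_{\mu_1}(f),\qquad
 \lim_k\lambda^+(\nu_k)=s\,\lambda^+(\mu_1),
\]
and $\lambda^+>0\ge\lambda^-$ at $\mu_1$-almost every point.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
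The second assertion of (1) is Lemma~\ref{le:tube} applied to
$\mu\in\mathcal S$. For the first, suppose that $a>a(\vfi)$ and that the sets
are not exponentially small. Chebyshev's inequality and Theorem~\ref{thm:A},
with the potential $q\vfi$, give
\[
 \max\{q\beta(\vfi),P(q,q\vfi)\}\ge qa\qquad\text{for all }0<q\le1 .
\]
Since $a>\beta(\vfi)$, for each such $q$ there is an ergodic $\nu_q$ with
\[
 \big(h_{\nu_q}(f)-\Sigma^+(\nu_q)\big)
 +q\Big(\Sigma^+(\nu_q)+\int\vfi\,d\nu_q\Big)\ge qa-q^2 .
\]
The first term is non-positive by Ruelle's inequality, and the factor
multiplying $q$ on the left is bounded. Hence
\[
 \Sigma^+(\nu_q)+\int\vfi\,d\nu_q\ge a-q
 \qquad\text{and}\qquad
 h_{\nu_q}(f)-\Sigma^+(\nu_q)\to0\ \text{ as }q\to0 .
\]
In particular $\liminf_{q\to0}h_{\nu_q}(f)\ge a-\beta(\vfi)>0$, so
$\Sigma^+(\nu_q)=\lambda^+(\nu_q)$ for small $q$. Along a sequence $q\to0$, the
measures $\nu_q$ converge to some $\mu$, and their entropies and exponents have
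the same positive limit.

Theorem~\ref{thm:bcs} now gives $h_{\mu_1}(f)\ge\lambda^+(\mu_1)$. By Ruelle's
inequality, almost every ergodic component of $\mu_1$ belongs to $\mathcal S$.
We conclude that
\[
 a\le s\Big(\lambda^+(\mu_1)+\int\vfi\,d\mu_1\Big)+(1-s)\int\vfi\,d\mu_0
 \le a(\vfi),
\]
a contradiction.

The first inequality of (2) follows from Chebyshev's inequality and
Theorem~\ref{thm:B}. For the rest, put $Y_n(q)=\int e^{qn\chi_n}\,d\Leb$ and
consider the probability measures $m_n=Y_n(q)^{-1}e^{qn\chi_n}\Leb$. For small
$t>0$, Theorem~\ref{thm:B} gives
\[
 \limsup_{n\to\infty}\frac1n\log m_n\{\pm(\chi_n-a)\ge\eta\}
 \le P^+(q\pm t)-P^+(q)\mp ta-t\eta .
\]
The right side is negative for small $t$, because $a$ is the derivative of
$P^+$ at $q$. So $m_n\{|\chi_n-a|<\eta\}\to1$. On this set the density of
$\Leb$ with respect to $m_n$ lies between $Y_n(q)e^{-qn(a+\eta)}$ and
$Y_n(q)e^{-qn(a-\eta)}$. This gives the stated rate.
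\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
A measure $\mu\in\mathcal S$ is hyperbolic, so the set $B$ of points whose
empirical measures converge to $\mu$ has positive area \cite{PS}. The
normalized restriction of area to $B$ is invariant, and by dominated
convergence it equals $\mu$. Hence $\lambda^+(\mu)\le\lambda_*$. Also
$\lambda_*\ge0$, so $a(0)\le\lambda_*$ and Theorem~\ref{thm:C}(1) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
We may assume that $\int\vfi\,d\mu=0$. Choose $s>0$ with
$s\max|\vfi|\le\lambda^+(\mu)$, so that $a(\pm s\vfi)=\lambda^+(\mu)$. Put
$\eta=s\omega/2$. At every point of the set in the statement, one choice of
sign gives
\[
 \log\|Df^n\|\pm sS_n\vfi\ge n\big(\lambda^+(\mu)+\eta\big).
\]
Apply Theorem~\ref{thm:C}(1) to $s\vfi$ and to $-s\vfi$.
\end{proof}

\end{document}
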